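\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\cond}[2]{\begin{equation}\label{#1}
  \parbox{.85\textwidth}{#2}\end{equation}}

\begin{document}
\title{Direct limits and a Kan--Thurston theorem\\ with finiteness conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Which sequences of abelian groups occur as the integral homology of a finitely presented group? Baumslag, Dyer and Miller showed that such a sequence is recursively presented, with its first two terms finitely generated, and obtained a partial converse. We prove the full converse.

For groups of type $\F_\infty$, the answer is that the sequence be recursively presented with all terms finitely generated. For groups of type $\FP_\infty$, it is just that all terms be finitely generated.

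These results come from a theorem about spaces. Every connected CW complex with finite skeleta is a plus construction on a group of type $\FP_\infty$. The group can be taken of type $\F_\infty$ if and only if the space has, up to homotopy, a recursively enumerable triangulation.
\end{abstract}

\section{Introduction.}

Bergman \cite{Be} observed that the fixed-point functor of a group commutes with direct limits precisely when the group is finitely generated. For monoids and small categories he found that the right condition is finite presentability of the trivial object. The heart of his argument is a test: divide by each finitely generated congruence, pass to the direct limit, and see what must already have happened at a finite stage. The test certifies finiteness even when the evident generators are infinite in number. Here we use it, with cohomology in place of fixed points, to impose finiteness conditions on a group without changing its homology.

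Call a group $G$ a \emph{model} of a connected CW complex $X$ if there is an \emph{acyclic} map $BG\to X$, that is, one inducing isomorphisms on homology for all local coefficient systems on $X$. Equivalently, $X$ is the plus construction on $BG$ with respect to a perfect normal subgroup. Kan and Thurston \cite{KT} proved that every $X$ has a model. If $X$ is finite, $BG$ can be taken finite \cite{BDH,Ma}, and even locally CAT(0) \cite{Le13}. But these constructions introduce new generators for simplices of every dimension. When $X$ is infinite-dimensional, with finitely many cells in each dimension, they do not even give a finitely generated group.

Baumslag, Dyer and Miller \cite{BDM} took up the question of which sequences $H_1(G),H_2(G),\dots$ arise from finitely presented groups. They showed that the sequence is recursively presented, with its first two terms finitely generated. They realized every such sequence that is given by \emph{untangled} presentations, those whose relators are a basis of the subgroup they generate. Miller's survey \cite{Mi} records the general converse as undecided, and I know of no later solution.

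We shall determine exactly which spaces have a model of type $\FP_n$ and, when the fundamental group is finitely presented, which have a model of type $\F_n$. The case $n=\infty$ is included (Theorem~\ref{Tspace}). The homology sequences of groups of each of these types can then be read off (Corollary~\ref{Chom}); type $\F_2$ is the problem of \cite{BDM}. Most of the work is needed for $n=\infty$.

The closest recent work concerns embeddings. Leary \cite{Le18} embedded every countable group in a group of type $\FP_2$. Fournier-Facio and Zaremsky \cite{FZ}, adapting an argument from \cite{BDM}, proposed ascending HNN extensions as a route to higher degrees. An OpenAI preprint \cite{OA} constructs a group of type $\F_\infty$ containing all finitely presented groups. Bartholdi and Mikhailov \cite{BM} embed every countable group in a group of type $\FP_n$ and, using an argument from \cite{OA}, in one of type $\FP_\infty$. Palmer and Wu \cite{PW} embed groups of type $\F_n$ in acyclic groups of type $\F_n$. None of these theorems preserves the homology of the given group.

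In \S\S\ref{Scomm}--\ref{Sacyc} we prove a version of those embedding theorems in which the overgroup is acyclic and varies continuously with the defining relations. The strategy there, commuting copies of a group followed by an ascending HNN extension, is that of \cite{OA}; complexes of groups are used for such a purpose in \cite{BM}. The new constructions come afterwards. In \S\ref{Samalg} we describe an amalgam that preserves homology and gains one degree of finiteness. In \S\ref{Sfix} we obtain, as a direct limit, a group isomorphic to its own amalgam.

A \emph{recursive presentation} has countably many generators and a recursively enumerable (r.e.) set of relators. A \emph{resolution} for $G$ is a resolution of $\Z$ by free left $\Z G$-modules. The group is of type $\FP_n$ if it has a resolution finitely generated in degrees $\le n$. For $2\le n\le\infty$, type $\F_n$ is equivalent to finite presentability together with type $\FP_n$ \cite[Ch.~VIII]{Br}.

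\section{Direct limits and finite generation.}\label{Slim}

Call a directed system $M=(M_i)$ of $G$-modules \emph{null} if its direct limit is zero, and put
\[
\Theta^m(G;M)=\varinjlim_i H^m(G;M_i).
\]
The following form of the test is due to Bieri--Eckmann and Brown \cite{BE,Br75}. I include the proof, which runs parallel to Bergman's argument for monoids.

\begin{lem}\label{Ltest}
For a group $G$ and an integer $n\ge0$, the following are equivalent:
\cond{cFP}{$G$ is of type $\FP_n$.}
\cond{cnull}{$\Theta^m(G;M)=0$ for all $m\le n$ and all null systems $M$.}
\end{lem}

\begin{proof}
A homomorphism from a finitely generated module to some $M_i$ becomes zero further along the system. So (\ref{cFP}) implies (\ref{cnull}).

For the converse, let $m<n$, and suppose that $Q$ is a resolution finitely generated in degrees $\le m$. Let $\Omega$ be the image of $Q_{m+1}$ in $Q_m$. The modules $\Omega/Y$, for $Y\subseteq\Omega$ finitely generated, form a null system. By (\ref{cnull}), the cocycle $Q_{m+1}\to\Omega\to\Omega/Y$ is a coboundary for some $Y$. Thus the quotient map $\Omega\to\Omega/Y$ extends to $Q_m$. Hence $\Omega/Y$ is finitely generated, and so is $\Omega$. We may therefore take $Q_{m+1}$ finitely generated.
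\end{proof}

Let $f:K\to G$ be a homomorphism. A \emph{chain map over $f$} is an $f$-equivariant, augmentation-preserving chain map from a resolution for $K$ to one for $G$. Such maps exist, and any two are equivariantly homotopic.

Call $f$ \emph{$n$-small} if some chain map over $f$ has image contained in a finitely generated submodule in each degree $\le n$. This does not depend on the resolutions, and it survives composition with any homomorphism on either side. In particular, a homomorphism that factors through a group of type $\FP_n$ is $n$-small. As in the first line of the proof above, an $n$-small map induces zero on $\Theta^m$ for $m\le n$.

\begin{lem}\label{LMV}
{\rm(i)} Let $G=G_1*_HG_2$. If $H$ is of type $\FP_n$ and both inclusions $G_i\to G$ are $(n+1)$-small, then $G$ is of type $\FP_{n+1}$.

{\rm(ii)} Let $\varphi$ be an injective endomorphism of $W$ such that, for each $n$, some power of $\varphi$ is $n$-small. Then
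\[
W*_\varphi=\langle W,t\mid t^{-1}ut=\varphi(u)\ (u\in W)\rangle
\]
is of type $\FP_\infty$.
\end{lem}

\begin{proof}
Direct limits are exact, so the Mayer--Vietoris sequences pass to $\Theta$. In (i) we get an exact sequence
\[
\Theta^{m-1}(H)\to\Theta^m(G)\to\Theta^m(G_1)\oplus\Theta^m(G_2).
\]
For $m\le n+1$, its first term and its second map are zero. In (ii) we get
\[
\Theta^{m-1}(W)\xrightarrow{1-\tau}\Theta^{m-1}(W)\to\Theta^m(W*_\varphi)
\to\Theta^m(W)\xrightarrow{1-\tau}\Theta^m(W).
\]
Here $\tau^k$ is $(\varphi^k)^*$ followed by the action of $t^k$ on coefficients. So $\tau$ is nilpotent in each degree, and $1-\tau$ is invertible. In both cases Lemma~\ref{Ltest} applies.
\end{proof}

\section{Commuting homomorphisms.}\label{Scomm}

We need a way to pass from $n$-small to $(n+1)$-small. Fix $n\ge1$ and $n$-small homomorphisms
\[
K_0\xrightarrow{f_1}K_1\xrightarrow{f_2}K,
\]
with chain maps $a_1:Q^0\to Q^1$ and $a_2:Q^1\to Q^2$ witnessing this. Let $S$ be a group with resolution $P$, and let $\Omega\subseteq Q^0_n$ and $\Omega'\subseteq P_n$ be the modules of cycles. For additive maps $u,v:\Omega\to\Omega'$, write $u\approx v$ if the image of $u-v$ lies in a finitely generated $S$-submodule of $\Omega'$.

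Given $h:K\to S$, choose a chain map $b:Q^1\to P$ over $hf_2$, and put
\[
h_\#=b\,a_1|_\Omega:\ \Omega\to\Omega'.
\]
When $K$ is of type $\FP_n$, we always use a single resolution, finitely generated in degrees $\le n$, and take $f_1,f_2,a_1,a_2$ to be identity maps. Then $h_\#$ is $h$-equivariant.

If $h,h':K\to S$ have commuting images, we write $h\cdot h'$ for their pointwise product, which is again a homomorphism.

\begin{lem}\label{Ladd}
Up to $\approx$, the map $h_\#$ is independent of $b$. Moreover:

{\rm(i)} If $s\in S$ centralizes $h(K)$, then $s\,h_\#\approx h_\#$.

{\rm(ii)} If $h$ is $(n+1)$-small, then $h_\#\approx0$. If $h_\#\approx0$, then $hf_2f_1$ is $(n+1)$-small.

{\rm(iii)} If $h$ and $h'$ have commuting images, then $(h\cdot h')_\#\approx h_\#+h'_\#$.
\end{lem}

\begin{proof}
Two choices of $b$ differ on cycles by $\partial\eta$, where $\eta$ is an equivariant homotopy. Since $a_1(Q^0_n)$ lies in a finitely generated submodule, the first assertion follows. In (i), $sb$ is another choice of $b$.

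(ii) If $h$ is $(n+1)$-small, choose $b$ so that $b(Q^1_{n+1})$ lies in a finitely generated submodule, and note that $h_\#(\Omega)\subseteq\partial b(Q^1_{n+1})$.

Now suppose $h_\#(\Omega)\subseteq\partial Y$, with $Y\subseteq P_{n+1}$ finitely generated. Keep $ba_1$ in degrees $\le n$. Send each basis element $q$ of $Q^0_{n+1}$ to an element of $Y$ whose boundary is $h_\#(\partial q)$. Extend to higher degrees by exactness of $P$. This chain map shows that $hf_2f_1$ is $(n+1)$-small.

(iii) Write $Q=Q^1$, let $\epsilon$ be its augmentation, and choose $v\in Q_0$ with $\epsilon(v)=1$. Let $\Delta:Q\to Q\otimes Q$ be a chain map over the diagonal of $K_1$, and put $\delta=(1\otimes\epsilon)\Delta$ and $\delta'=(\epsilon\otimes1)\Delta$.

The truncation $Q'=Q_{\le n}$ has homology only in degrees $0$ and $n$, and that homology is free abelian. By the K\"unneth formula, an $n$-cycle of $Q'\otimes Q'$ killed by both $1\otimes\epsilon$ and $\epsilon\otimes1$ is a boundary. So for each $n$-cycle $z$ of $Q$,
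\begin{equation}\label{ekun}
\Delta z-\delta z\otimes v-v\otimes\delta'z\ \in\ \partial\big((Q'\otimes Q')_{n+1}\big).
\end{equation}
Let $\mu:Q^2\otimes Q^2\to P$ be a chain map over $(k,k')\mapsto h(k)h'(k')$, and put $\nu=\mu(a_2\otimes a_2)$. By the choice of $a_2$, the map $\nu$ carries $(Q'\otimes Q')_{n+1}$ into a finitely generated submodule. The maps
\[
\nu\Delta,\qquad \nu(\delta(-)\otimes v),\qquad \nu(v\otimes\delta'(-))
\]
are choices of $b$ for $h\cdot h'$, $h$ and $h'$ respectively. Apply $\nu$ to (\ref{ekun}), with $z\in a_1(\Omega)$.
\end{proof}

\section{Acyclic overgroups, uniformly.}\label{Sacyc}

For a group $K$, let $S(K)$ be the universal group with homomorphisms
\[
d,\ f_{ij}:K\to S(K)\qquad(1\le i\le4,\ 1\le j\le5)
\]
such that
\cond{cgrid}{distinct $f_{ij}$ in the same row or column have commuting images, and the pointwise product along each row and each column is $d$.}
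Suppose we assign to homomorphisms elements of an abelian group, additively on commuting products. Summing over the array by rows gives four times the value at $d$, and summing by columns gives five times that value. So the value at $d$ is zero. This counting device goes back to Greechie's lattices without states \cite{Gr}.

\begin{lem}\label{Lgrid}
The map $d:K\to S(K)$ is injective.
\end{lem}

\begin{proof}
We use \cite[Theorem II.12.28]{BH}: the local groups of a nonpositively curved simple complex of groups over a simply connected complex embed in its colimit. For a finite Euclidean $2$-complex, the curvature condition says that the vertex links in the local developments have no embedded loop shorter than $2\pi$.

Take the cone, with apex $o$, on the barycentric subdivision of the complete bipartite graph $K_{4,5}$. Its other vertices are the rows, the columns and the positions $(i,j)$. Put $K^5$ at each row, $K^4$ at each column, $K^2$ at each position, and $K$ at $o$. The group at $o$ maps diagonally to all the others. The group at $(i,j)$ maps to its row and to its column by sending $(k,k')$ to the tuple with $k$ in position $(i,j)$ and $k'$ elsewhere. The colimit is $S(K)$, and $d$ is the map from the group at $o$.

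Give each triangle the angle $\pi/2$ at its position vertex and $\pi/4$ at its other two vertices. The link at $o$ has girth $8$. The link at a position is a complete bipartite graph, so it has girth at least $4$.

At a row or column, the link is the incidence graph between cosets of the diagonal and cosets of the position groups. An embedded loop of length less than $8$ would give two or three nontrivial elements, in distinct direct factors, whose product is diagonal. There are at least four factors, so one coordinate of that product is trivial. Being diagonal, the product is then trivial, which is impossible.
\end{proof}

Higman's group
\[
\mathrm{Hig}=\langle h_i\ (i\in\Z/4)\mid h_{i+1}^{-1}h_ih_{i+1}=h_i^2\rangle
\]
is acyclic and torsion-free, with aspherical presentation complex \cite{DV}.

\begin{prop}\label{Ptorus}
Let $W$ be finitely generated, let $\iota:S(W)\to W$ be injective, and put $\varphi=\iota d$. Then
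\[
U=(W*_\varphi)*_{t=h_1}\mathrm{Hig}
\]
is an acyclic group of type $\FP_\infty$ containing $W$.
\end{prop}

\begin{proof}
The map $\varphi$ is injective by Lemma~\ref{Lgrid}, and $1$-small since $W$ is finitely generated. Suppose $\varphi^k$ is $n$-small, and apply Lemma~\ref{Ladd} with $f_1=f_2=\varphi^k$. By (\ref{cgrid}) we have $4d_\#\approx5d_\#$, so $d_\#\approx0$. Hence $\varphi^{2k+1}$ is $(n+1)$-small. By Lemma~\ref{LMV}, $W*_\varphi$ is of type $\FP_\infty$, and therefore so is $U$.

Now take homology with coefficients in a field. Suppose $\psi=\varphi^{n-1}$ kills $H_i(W)$ for $0<i<n$, and let $z\in\psi_*H_n(W)$. The diagonal sends $z$ to $z\otimes1+1\otimes z$, so $h\mapsto h_*z$ is additive on commuting products. Hence $d_*z=0$, and $\varphi^n$ kills $H_n(W)$.

Thus $1-\varphi_*$ is invertible in all positive degrees, and $\langle t\rangle\to W*_\varphi$ is a homology isomorphism. By Mayer--Vietoris, $U$ is acyclic over every field, and hence over $\Z$.
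\end{proof}

Our first application also follows from \cite{OA} and \cite{PW}.

\begin{cor}\label{Cuniv}
There is an acyclic group of type $\F_\infty$ containing every finitely generated recursively presented group.
\end{cor}

\begin{proof}
By \cite{Hi}, some finitely presented group $W$ contains all such groups. It suffices to impose (\ref{cgrid}) on generators, so $S(W)$ is finitely presented and embeds in $W$. The group $U$ of Proposition~\ref{Ptorus} is then finitely presented.
\end{proof}

The second application is the uniform statement we shall need.

\begin{prop}\label{Punif}
To each set $R$ of words in letters $\eta_1,\eta_2,\dots$ one can assign a set $R^\dagger$ of words in seven fixed letters, presenting a group $U_R$, so that:

{\rm(i)} $U_R$ is acyclic and of type $\FP_\infty$.

{\rm(ii)} The group $\langle\eta_1,\eta_2,\dots\mid R\rangle$ embeds in $U_R$, each $\eta_i$ going to a computable word that is independent of $R$.

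{\rm(iii)} The map $R\mapsto R^\dagger$ preserves inclusions and increasing unions, and an enumeration of $R$ effectively yields one of $R^\dagger$.
\end{prop}

\begin{proof}
Recall the construction of \cite{HNN}. Put $v_i=x^iyx^{-i}$ and $w(\xi_i)=z^{-1}v_izv_i^{-1}$. For any group $C=\langle\xi_1,\xi_2,\dots\mid T\rangle$, the group $\langle x,y,z\mid w(T)\rangle$ is the HNN extension of $C*\langle x,y\rangle$ that conjugates the free family $(v_i)$ to the free family $(\xi_iv_i)$. So $w$ embeds $C$ in it.

Let the list $\xi_1,\xi_2,\dots$ consist of the $\eta_i$ together with $21$ copies of $x,y,z$, one copy for $d$ and one for each $f_{ij}$. Let $\sigma_1,\dots,\sigma_{21}$ be the substitutions of these copies for $x,y,z$. Let $\Gamma$ be the finite set of relators expressing (\ref{cgrid}) on these letters.

Define $R^*$ to be the least set of words in $x,y,z$ that contains $w(R\cup\Gamma)$ and is closed under all the $w\sigma_l$. Then
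\[
R^*=w\Big(R\cup\Gamma\cup\bigcup_l\sigma_l(R^*)\Big).
\]
So $W=\langle x,y,z\mid R^*\rangle$ contains $\langle\eta_1,\eta_2,\dots\mid R\rangle*S(W)$. Take for $U_R$ the group of Proposition~\ref{Ptorus}. It is presented on $x,y,z,h_1,\dots,h_4$ by $R^*$ and seven relators independent of $R$. Assertions (i)--(iii) follow.
\end{proof}

\section{An amalgam that gains one degree.}\label{Samalg}

Fix a group $\pi$. A \emph{group over $\pi$} is a group with a surjection to $\pi$. A homomorphism commuting with these surjections is an \emph{equivalence} if it induces isomorphisms on $H_*(-;\Z\pi)$, that is, on the integral homology of the kernels.

Call a group $G$ over $\pi$ \emph{$n$-finite} if
\cond{cfin}{for a resolution $Q$ for $G$, the complex $\Z\pi\otimes_GQ$ is chain homotopy equivalent to a nonnegative complex of free $\Z\pi$-modules that is finitely generated in degrees $\le n$.}
An equivalence induces a homotopy equivalence of these complexes. So its source is $n$-finite if and only if its target is. If some group over $\pi$ is $1$-finite, then $\Z$ is a finitely presented $\Z\pi$-module, so $\pi$ is finitely generated.

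Suppose now that we are given
\cond{cdata}{a group $G$ over $\pi$, with kernel $N$; an acyclic group $A$; a homomorphism $\alpha:A\to G$ whose image has normal closure $N$; and an embedding $e$ of $G*A$ in an acyclic group $U$.}
Let $\rho_1,\rho_2:G*A\to G$ both be the identity on $G$, with $\rho_1|_A=\alpha$ and $\rho_2|_A$ trivial. Form the amalgam
\[
D=(G\times U)*_{G*A}(G\times U)
\]
along the embeddings $(\rho_1,e)$ and $(\rho_2,e)$. This is a relative of Higman's rope trick \cite{Hi}.

Write $\gamma_i:G\to D$ and $u_i:U\to D$ for the inclusions into the $i$th factor, and put $U_i=u_i(U)$. The amalgamating relations are
\begin{equation}\label{eglue}
\gamma_1(\rho_1x)\,u_1(ex)=\gamma_2(\rho_2x)\,u_2(ex)\qquad(x\in G*A).
\end{equation}

\begin{lem}\label{LD}
{\rm(i)} The quotient of $D$ by the normal closure of $U_1$ and $U_2$ is $\pi$, and $\gamma_1:G\to D$ is an injective equivalence.

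{\rm(ii)} We have $\gamma_1(N)\subseteq\langle U_1,U_2\rangle$, and $D$ is generated by $\gamma_1(G)$, $U_1$ and $U_2$.
\end{lem}

\begin{proof}
(i) Killing the $U_i$ in (\ref{eglue}) identifies $\gamma_1$ with $\gamma_2$ and kills $\alpha(A)$, leaving $\pi$.

Since $A$ and $U$ are acyclic and map trivially to $\pi$, the inclusion $G\to G*A$ and the projection $G\times U\to G$ are equivalences. The composite $G\to G*A\to G\times U\to G$ is the identity for each of the two embeddings, so both embeddings are equivalences. By Mayer--Vietoris, so is $\gamma_1$.

(ii) We have $\rho_1(\ker\rho_2)=N$. For $x\in\ker\rho_2$, relation (\ref{eglue}) reads
\begin{equation}\label{eN}
\gamma_1(\rho_1x)=u_2(ex)\,u_1(ex)^{-1}.
\end{equation}
Taking $x\in G$ in (\ref{eglue}) expresses $\gamma_2(G)$ in terms of $\gamma_1(G)$, $U_1$ and $U_2$.
\end{proof}

Here is the point of the construction. For the purposes of Lemma~\ref{Ladd}, the two copies of $G$ in $D$ are indistinguishable. One is centralized by $U_1$ and the other by $U_2$, and these two groups together generate a subgroup containing $\gamma_1(N)$. So only $N$-coinvariants matter, and those are controlled by (\ref{cfin}).

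\begin{prop}\label{Pgain}
In {\rm(\ref{cdata})}, suppose that $A$ and $U$ are of type $\FP_\infty$. Let $m\ge0$. If $G$ is of type $\FP_m$ and is $(m+1)$-finite, then $D$ is of type $\FP_{m+1}$.
\end{prop}

\begin{proof}
If $m=0$, then $\pi$ is finitely generated, and so is $D$ by Lemma~\ref{LD}(ii).

Let $m\ge1$. Take a resolution $Q$ for $G$ that is finitely generated in degrees $\le m$, and let $\Omega\subseteq Q_m$ be the module of cycles.

We first show that $\Z\pi\otimes_G\Omega$ is finitely generated. Put $\bar Q=\Z\pi\otimes_GQ$, so that $\Z\pi\otimes_G\Omega=\bar Q_{m+1}/\partial\bar Q_{m+2}$. By (\ref{cfin}) there are chain maps $p:\bar Q\to C$ and $q:C\to\bar Q$, with $C_{m+1}$ finitely generated, and a homotopy $\eta$ such that
\[
1=qp+\partial\eta+\eta\partial.
\]
So our module is generated by the images of $q(C_{m+1})$ and $\eta(\bar Q_m)$, both of which are finitely generated.

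Now apply Lemma~\ref{Ladd} with $K=G$, $S=D$ and $n=m$. On $G$, relation (\ref{eglue}) says that
\[
\gamma_1\cdot(u_1e)=\gamma_2\cdot(u_2e).
\]
The maps $u_ie$ factor through $U$, so they are $(m+1)$-small. Parts (ii) and (iii) of that lemma give $\gamma_{1\#}\approx\gamma_{2\#}$. By part (i), it follows that $s\gamma_{1\#}\approx\gamma_{1\#}$ for each $s$ in $U_1$ or $U_2$. Hence the same holds for each $s\in\langle U_1,U_2\rangle$, and in particular for each $s\in\gamma_1\alpha(A)$.

Apply this to the images of a finite generating set of $A$. We obtain one finitely generated $D$-submodule $Y\subseteq\Omega'$ such that $\alpha(A)$ acts trivially on the image of
\[
\Omega\xrightarrow{\gamma_{1\#}}\Omega'\to\Omega'/Y.
\]
That image is a $G$-module, so $N$ also acts trivially on it. It is therefore a quotient of $\Z\pi\otimes_G\Omega$, and is finitely generated. Thus $\gamma_{1\#}\approx0$, and so $\gamma_{2\#}\approx0$. Hence both $\gamma_i$ are $(m+1)$-small.

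Finally, $G\times U$ is of type $\FP_m$. Its $i$th inclusion in $D$ is the commuting product of $\gamma_i\,\mathrm{pr}_G$ and $u_i\,\mathrm{pr}_U$, both of which are $(m+1)$-small. By Lemma~\ref{Ladd}, that inclusion is $(m+1)$-small. Since $G*A$ is of type $\FP_m$, Lemma~\ref{LMV}(i) completes the proof.
\end{proof}

The same amalgam also disposes of superfluous relators.

\begin{prop}\label{Pfp}
In {\rm(\ref{cdata})}, suppose that $G$ is of type $\FP_2$, that $A$ is finitely generated, and that $U$ and $\pi$ are finitely presented. Then $D$ is finitely presented.
\end{prop}

\begin{proof}
Write $G=F/R$, with $F$ free of finite rank. Let $\tilde A$ be free on a finite generating set of $A$, and lift $\alpha$ to a map $\tilde A\to F$.

Choose a finite subset $R_0\subseteq R$ that generates the relation module $R/[R,R]$ and that, together with the image of $\tilde A$, normally generates the kernel of $F\to\pi$. Let $\tilde G$ be the quotient of $F$ by the normal closure of $R_0$. Then $J=\ker(\tilde G\to G)$ is perfect, and it lies in the normal closure $\tilde N$ of the image of $\tilde A$ in $\tilde G$.

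Let $\tilde D$ be the pushout defined by (\ref{eglue}), with $\tilde G,\tilde A$ in place of $G,A$, and with $e$ replaced by the composite $\tilde G*\tilde A\to G*A\to U$. It is finitely presented, and $D$ is obtained from it by killing $\gamma_1(J)$ and $\gamma_2(J)$.

For $x\in J$, relation (\ref{eglue}) gives $\gamma_1(x)=\gamma_2(x)$ in $\tilde D$. So $\gamma_1(J)$ commutes with both $U_1$ and $U_2$. But (\ref{eN}) also holds in $\tilde D$, whence
\[
\gamma_1(J)\subseteq\gamma_1(\tilde N)\subseteq\langle U_1,U_2\rangle.
\]
Thus $\gamma_1(J)$ is both abelian and perfect. It is trivial, and $\tilde D=D$.
\end{proof}

\section{A fixed point, and a precise criterion.}\label{Sfix}

Iterating Proposition~\ref{Pgain} gains any finite number of degrees. To gain them all, we cannot take the union along the inclusions $\gamma_1$, since each step adds generators. Instead we arrange that every stage is a quotient of the one before.

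\begin{thm}\label{Tgroup}
Let $K$ be a countable group, $N$ a perfect normal subgroup, and $\pi=K/N$. For $1\le n\le\infty$, the following conditions are equivalent:
\cond{cK}{$K$ is $n$-finite over $\pi$.}
\cond{cG}{There is an injective equivalence from $K$ to a group over $\pi$ of type $\FP_n$.}
Suppose moreover that $n\ge2$, that $\pi$ is finitely presented, and that $K$ has a recursive presentation in which $N$ is r.e. Then the group in {\rm(\ref{cG})} can be taken of type $\F_n$.
\end{thm}

\begin{proof}
Clearly (\ref{cG}) implies (\ref{cK}). Assume (\ref{cK}).

\emph{Preparation.} We recall an argument of Heller \cite{He}. Let $p:F\to N$ be a surjection from a countable free group. Since $N$ is perfect, there is an endomorphism $\psi$ of $F$ with $\psi(F)\subseteq[F,F]$ and $p\psi=p$. Homology commutes with direct limits, so the direct limit $L$ of $F\xrightarrow{\psi}F\xrightarrow{\psi}\cdots$ is acyclic. It maps onto $N$.

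Embed $K*L$ in a group $U$ as in Proposition~\ref{Punif}, and form the amalgam of \S\ref{Samalg}. By Lemma~\ref{LD}(i), we may replace $K$ by this amalgam. We may thus assume that there is an acyclic group $A_0$ of type $\FP_\infty$, namely $U*U$, and a map $A_0\to K$ whose image normally generates $\ker(K\to\pi)$.

\emph{An operator on normal subgroups.} Let $V=U_\varnothing$. By Proposition~\ref{Punif}(iii), every $U_R$ is a quotient of $V$. Put
\[
E=K*V*V,\qquad A=A_0*V*V.
\]
Make $E$ a group over $\pi$ by killing both copies of $V$. The evident map $A\to E$ has image normally generating $\ker(E\to\pi)$. Fix a surjection to $E*A$ from the free group on $\eta_1,\eta_2,\dots$.

Let $\Lambda\subseteq\ker(E\to\pi)$ be a normal subgroup of $E$, and put $G=E/\Lambda$. Let $R(\Lambda)$ be the set of all words in the $\eta_i$ that are trivial in $G*A$. With $U=U_{R(\Lambda)}$ we have data as in (\ref{cdata}), and hence an amalgam $D(\Lambda)$.

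Define a homomorphism $E\to D(\Lambda)$ over $\pi$ as follows. On $K$ it is
\[
K\to G\xrightarrow{\gamma_1}D(\Lambda),
\]
and on the two copies of $V$ it is given by the quotient maps onto $U_1$ and $U_2$. The group $G$ is generated by the images of $K$ and $A$, so Lemma~\ref{LD}(ii) shows that this homomorphism is surjective. Denote its kernel by $\Phi(\Lambda)$.

The group $D(\Lambda)$ has a presentation on a fixed set of generators. Its relators are some fixed words, two copies of the words representing elements of $\Lambda$, and two copies of $R(\Lambda)^\dagger$. The map from $E$ is given by fixed words. By Proposition~\ref{Punif}(iii), therefore, $\Phi$ preserves inclusions and increasing unions.

\emph{The direct limit.} Put $\Lambda_0=1$ and $\Lambda_{j+1}=\Phi(\Lambda_j)$. This is an increasing sequence, and its union $\Lambda$ satisfies $\Phi(\Lambda)=\Lambda$. So $G=E/\Lambda$ satisfies
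\begin{equation}\label{efix}
G\cong D(\Lambda)=(G\times U)*_{G*A}(G\times U).
\end{equation}

Let $\kappa_j:K\to E/\Lambda_j$ be the natural maps. The map $\kappa_0$ is an injective equivalence, since $V$ is acyclic. Under the identification $E/\Lambda_{j+1}=D(\Lambda_j)$ we have $\kappa_{j+1}=\gamma_1\kappa_j$. By Lemma~\ref{LD}(i), every $\kappa_j$ is an injective equivalence. Passing to the direct limit, so is $K\to G$.

In particular $G$ is $n$-finite. If $m<n$ and $G$ is of type $\FP_m$, then Proposition~\ref{Pgain} and (\ref{efix}) show that $G$ is of type $\FP_{m+1}$. Every group is of type $\FP_0$, so $G$ is of type $\FP_n$. This proves (\ref{cG}).

\emph{Finite presentation.} Under the additional hypotheses, each step above is effective. We can take the generators of $F$ to map to an enumeration of $N$, and find $\psi$ by searching for expressions of these elements as products of commutators. Then $L$, $A$ and $E$ are recursively presented. An enumeration of $\Lambda_j$ effectively yields one of $\Lambda_{j+1}$, so $\Lambda$ is r.e.

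Thus $G*A$ is finitely generated and recursively presented. Embed it in the group of Corollary~\ref{Cuniv}, and form the amalgam once more. The result is of type $\FP_n$, being an amalgam of groups of that type along a subgroup of that type. It is finitely presented by Proposition~\ref{Pfp}. It receives an injective equivalence from $G$ by Lemma~\ref{LD}(i).
\end{proof}

\section{Spaces.}\label{Sspace}

Call a space \emph{recursive} if it is homotopy equivalent to a simplicial complex whose vertices are natural numbers and whose set of simplices is r.e.

We use the Kan--Thurston theorem in Maunder's form \cite{Ma}. For a connected simplicial complex $Y$, it gives an aspherical complex $TY$ and an acyclic map $TY\to Y$. One takes $TY=Y$ in dimension $\le1$. When a simplex $\sigma$ of higher dimension is added, one glues along $T(\partial\sigma)$ the classifying space of an acyclic group containing $\pi_1T(\partial\sigma)$.

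Any such acyclic group will serve, and we take the one supplied by Proposition~\ref{Punif}. Then $\pi_1TY$ is countable if $Y$ is. If $Y$ is r.e., van Kampen's theorem gives, simplex by simplex, a recursive presentation of $\pi_1TY$ and a computable map to the edge-path group of $Y$. The kernel of that map is r.e.

\begin{thm}\label{Tspace}
Let $X$ be a connected countable CW complex with fundamental group $\pi$. For $1\le n\le\infty$, the following conditions are equivalent:
\cond{cXFP}{$X$ has a model of type $\FP_n$.}
\cond{cXch}{The cellular chain complex of the universal cover of $X$ is homotopy equivalent to a nonnegative complex of free $\Z\pi$-modules that is finitely generated in degrees $\le n$.}
If $n\ge2$ and $\pi$ is finitely presented, the following are also equivalent:
\cond{cXF}{$X$ has a model of type $\F_n$.}
\cond{cXrec}{$X$ is recursive and satisfies {\rm(\ref{cXch})}.}
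In particular, every connected CW complex with finite skeleta has a model of type $\FP_\infty$. It has a model of type $\F_\infty$ if and only if it is recursive.
\end{thm}

\begin{proof}
If $K$ is a model of $X$, then $K\to\pi$ is surjective with perfect kernel, and the complex in (\ref{cfin}) is homotopy equivalent to the chain complex in (\ref{cXch}). So (\ref{cXFP}) implies (\ref{cXch}).

Assume (\ref{cXch}). Take a countable model $K$ as above, and an equivalence $K\to G$ with $G$ of type $\FP_n$, as in Theorem~\ref{Tgroup}. The kernel of $G\to\pi$ is perfect, since it has the same homology as the kernel of $K\to\pi$.

Form the plus constructions with respect to these kernels. The map $BK^+\to BG^+$ induces isomorphisms on fundamental groups and on the homology of universal covers. It is therefore a homotopy equivalence, and
\[
BG\to BG^+\simeq BK^+\simeq X
\]
is acyclic. This proves (\ref{cXFP}). If $X$ is recursive and $\pi$ is finitely presented, the last assertion of Theorem~\ref{Tgroup} applies. So (\ref{cXrec}) implies (\ref{cXF}).

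It remains to show that a finitely presented model $G$ makes $X$ recursive. Start with a triangulated finite presentation complex for $G$. Successively attach triangulated mapping cones of simplicial maps from subdivided spheres of dimension $\ge2$, dovetailing so that every such map into every finite stage is eventually treated. This gives an r.e. triangulation of a $BG$.

Since $\pi$ is finitely presented, the kernel of $G\to\pi$ is normally finitely generated. So $X\simeq BG^+$ is obtained by attaching finitely many $2$-cells and $3$-cells, and these can be attached simplicially.
\end{proof}

\section{Two corollaries.}\label{Scor}

A sequence of abelian groups is \emph{recursively presented} if a single algorithm enumerates, for each $i$, a presentation of the $i$th term. The case $n=2$ of part (ii) below solves the problem of Baumslag, Dyer and Miller.

\begin{cor}\label{Chom}
Let $B_1,B_2,\dots$ be countable abelian groups.

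{\rm(i)} For $1\le n\le\infty$, there is a group $G$ of type $\FP_n$ with $H_i(G;\Z)\cong B_i$ for all $i\ge1$ if and only if $B_i$ is finitely generated for all $i\le n$.

{\rm(ii)} For $2\le n\le\infty$, there is such a group of type $\F_n$ if and only if, in addition, the sequence is recursively presented.
\end{cor}

\begin{proof}
Finite generation is clearly necessary, and the necessity of a recursive presentation is proved in \cite{BDM}.

For the converse, let $X_1$ be a finite wedge of circles and of circles with a disc attached by a map of nonzero degree, chosen so that $H_1(X_1)=B_1$. Then $H_2(X_1)=0$. For $i\ge2$, let $X_i$ be a simply connected Moore space $M(B_i,i)$ with one vertex and all other cells in dimensions $i$ and $i+1$. Take $X_i$ finite when $i\le n$.

The wedge $X=\bigvee_iX_i$ has the required homology, a finite $n$-skeleton, and a finitely presented fundamental group. Theorem~\ref{Tspace} gives (i). It also gives (ii), once we show that $X$ is recursive.

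For $i\ge2$, stopping the enumeration after $s$ steps gives a finitely presented abelian group $B_{i,s}$, and $B_i=\varinjlim_sB_{i,s}$. Construct finite triangulated Moore spaces $M(B_{i,s},i)$, with their homology identified with $B_{i,s}$.

Each homomorphism $B_{i,s}\to B_{i,s+1}$ is induced by a map of Moore spaces, and hence by a simplicial map from a subdivision. Such a map can be found by search, since induced maps on homology are computable. The mapping telescope thus has an r.e. triangulation, uniformly in $i$. It is simply connected, and its only reduced homology is $B_i$, in degree $i$. So it is homotopy equivalent to $X_i$.
\end{proof}

The case $\pi=1$ of Theorem~\ref{Tgroup} is a form of Higman's embedding theorem that preserves homology.

\begin{cor}\label{Cperf}
Let $K$ be a countable perfect group and $1\le n\le\infty$. There is an embedding of $K$ in a group of type $\FP_n$ that induces isomorphisms on all integral homology groups if and only if $H_i(K)$ is finitely generated for all $i\le n$. If $K$ is recursively presented and $n\ge2$, the overgroup can then be taken of type $\F_n$.
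\end{cor}

\begin{proof}
A complex of free abelian groups is homotopy equivalent to the direct sum of two-term free resolutions of its homology groups. So for $\pi=1$, condition (\ref{cfin}) says exactly that $H_i(K)$ is finitely generated for $i\le n$.
\end{proof}

\section{Remarks.}

Theorem~\ref{Tspace} realizes more than homology groups, since an acyclic map also preserves cup products and cohomology operations. For instance, each $K(\Z,m)$ has the homotopy type of a complex with finite skeleta, and its standard simplicial model is computable. So it has a model of type $\F_\infty$. For $m=2$ we get a group of type $\F_\infty$ whose integral cohomology ring is polynomial on one generator of degree $2$.

The distinction between $\FP_\infty$ and $\F_\infty$ in that theorem is real. As $I$ ranges over the sets of integers $\ge2$, the spaces $\bigvee_{i\in I}S^i$ all have finite skeleta, and no two have the same homology. All of them have models of type $\FP_\infty$, but only countably many can have finitely presented models.

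I have made no attempt to control torsion or the word problem in the groups constructed. The proof also depends heavily on commuting subgroups, both in (\ref{cgrid}) and in the factors $G\times U$. I do not know whether every space with finite skeleta has a model of type $\FP_\infty$ containing no copy of $\Z^2$.

\end{document}
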